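\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\MF}{\operatorname{MF}}
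\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\chara}{\operatorname{char}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Dsg}{\mathrm{D}_{\mathrm{sg}}}
\newcommand{\Dgr}{\mathrm{D}^{\mathrm{gr}}_{\mathrm{sg}}}
\newcommand{\Lot}{\otimes^{\mathbf{L}}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\gen}[2]{\langle #1 \rangle_{#2}}

\begin{document}
\title{Kn\"orrer Covers and Rouquier Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homotopy category of matrix factorizations of a polynomial in $n$ variables over a perfect field has Rouquier dimension at most $4n+1$, however singular the polynomial is. More generally, we bound the dimension of the bounded derived category of an arbitrary closed subscheme of a smooth affine $n$-fold in terms of $n$ alone. In positive characteristic, the Frobenius trivializes a version of Kn\"orrer's branched cover. This lowers the first bound to $n$, and it proves Orlov's dimension conjecture, up to an additive error of $2$, for all hypersurfaces of degree at least $d+2$ in $\PP^{d+1}$ in that setting.
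\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Fix a field $k$ and a nonconstant polynomial $f \in Q = k[x_1, \dots, x_n]$. We ask how complicated the homotopy category $[\MF(Q,f)]$ of matrix factorizations of $f$ can be. Over $\C$ and $\R$, this category is closely tied to topology. Buchweitz-van Straten \cite{BvS} and Brown \cite{Bro} attach to a matrix factorization a class in the topological $K$-theory of the Milnor fiber, and Brown shows that this construction carries Kn\"orrer periodicity to Bott periodicity. Now, the Milnor fiber of a complex polynomial has the homotopy type of a CW complex of dimension at most $n-1$ (\cite{Mil} Theorem 5.1). Worse singularities require more cells, but the cells can always be attached in $n$ layers. We show that matrix factorizations share this uniformity.

The invariant that counts layers in a triangulated category is Rouquier's \emph{dimension} \cite{Rou}. It is the least number of mapping cones needed to build all objects from a single one, when shifts, finite sums, and summands are free (see Section~\ref{background}). The standard estimate for matrix factorizations is due to Ballard-Favero-Katzarkov:

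\begin{thm}[\cite{BFK12} Section 4]
Suppose $k$ is algebraically closed of characteristic $0$ and $f$ has an isolated singularity at the origin. If $\ell$ is the Loewy length of the Tjurina algebra of $f$, then
$$\dim\, [\MF(k[[x_1, \dots, x_n]], f)] \le 2\ell - 1.$$
\end{thm}

For a form of degree $m$ one has $\ell = n(m-2)+1$, so this estimate is unbounded even for plane curves. The later bounds of Dao-Takahashi \cite{DT} also depend on the Jacobian ideal. The general finiteness theorems of Rouquier \cite{Rou}, Neeman \cite{Nee}, and Aoki \cite{Aok} do not give estimates independent of the singularities. Our first result removes the dependence on $f$:

\begin{thm}
\label{thm1}
Let $k$ be a perfect field. For every nonconstant $f \in Q = k[x_1, \dots, x_n]$,
$$\dim\, [\MF(Q,f)] \le 4n+1.$$
If $\chara(k) > 0$, then $\dim\, [\MF(Q,f)] \le n$. When $f$ has an isolated singularity at the origin, the same bounds hold with $k[[x_1, \dots, x_n]]$ in place of $Q$.
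\end{thm}

The phenomenon is not special to hypersurfaces. In Section~\ref{ch1}, we prove the following statement, in which $Z$ may be reducible, nonreduced, and far from Cohen-Macaulay.

\begin{thm}
\label{thm2}
Let $W$ be a smooth, irreducible, quasi-projective variety of dimension $n$ over a perfect field $k$. If $\chara(k) > 0$, assume $W$ is affine. Let $Z \subsetneq W$ be a nonempty closed subscheme, and let $q \le n$ be the largest projective dimension of a stalk of $\OO_Z$ over $\OO_W$. Then
$$\dim \Db(Z) \le 2q(2n+1) - 1.$$
\end{thm}

For instance, the bounded derived category of a commutative algebra with $n \ge 1$ generators over a perfect field has dimension less than $4n^2+2n$, and that of a complex plane curve has dimension at most $9$. No bound in terms of Krull dimension is possible, since the Artinian ring $k[x_1, \dots, x_n]/(x_1^2, \dots, x_n^2)$ has a derived category of dimension at least $n-1$ \cite{BIKO}.

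In Section~\ref{ch2}, we obtain much sharper bounds in positive characteristic, and these are new even for smooth projective varieties. Orlov conjectured in \cite{OrlDim} that $\dim \Db(X) = d$ for every smooth quasi-projective variety $X$ of dimension $d$. The general bounds are Rouquier's, $d \le \dim \Db(X) \le 2d$. Better upper bounds are known for special equations, such as Fermat polynomials \cite{BFK14}, but we know of none for general hypersurfaces of large degree.

\begin{thm}
\label{thm3}
Let $k$ be a perfect field of positive characteristic, and let $X \subseteq \PP^{d+1}_k$ be a reduced hypersurface of degree at least $d+2$, where $d \ge 1$. Then
$$d \le \dim \Db(X) \le d+2.$$
\end{thm}

All of the proofs start from the branched cover $z^2 = f$ on which Kn\"orrer based his periodicity theorem \cite{Kno}. The cover is usually singular, so we pass to a smooth variety over which it becomes trivial. In Section~\ref{ch1}, this is an alteration on which the ideal of $Z$ is the square of an invertible ideal. In Section~\ref{ch2}, we use the cover $z^p = f$, which becomes a constant family of fat points after pulling back along the Frobenius.

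Several ingredients come from earlier work. The splitting of a module off its reduction from a branched cover is due to Kn\"orrer \cite{Kno} and Herzog-Popescu \cite{HP}, and its relation to first-order liftings appears in \cite{ADS} and \cite{AC}. Descent of generators along alterations is used in \cite{Nee}, \cite{Aok}, and \cite{Lan}. Frobenius pushforwards are shown to be generators in \cite{BILMP}, where complete intersections are also treated. What is new here, to our knowledge, is the combination of the cover with its trivialization, which makes the number of cones independent of the equations.

We do not prove Orlov's conjecture, and we do not know whether Theorem~\ref{thm3} holds in characteristic $0$. Nor do we know whether the quadratic bound in Theorem~\ref{thm2} can be made linear.

\section{A uniform bound on dimension}
\label{ch1}

This section contains the proof of Theorem~\ref{thm2} and its consequences for matrix factorizations. We first collect the background we need.

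\subsection{Dimensions of triangulated categories}
\label{background}

\begin{defn}[\cite{BVdB}, \cite{Rou}]
Let $G$ be an object of a triangulated category $\cT$. Write $\gen{G}{1}$ for the collection of summands of finite direct sums of shifts of $G$. Write $\gen{G}{s+1}$ for the collection of summands of objects $X$ that fit into a distinguished triangle $X_1 \to X \to X_2 \to X_1[1]$ with $X_1 \in \gen{G}{s}$ and $X_2 \in \gen{G}{1}$. The \emph{dimension} of $\cT$ is the least $d$ such that $\cT = \gen{G}{d+1}$ for some $G$.
\end{defn}

By the octahedral axiom, an extension of an object of $\gen{G}{s}$ by an object of $\gen{G}{t}$ lies in $\gen{G}{s+t}$. An exact functor $\Phi: \cT \to \cT'$ is \emph{dense} if every object of $\cT'$ is a summand of an object in its image. In that case, $\cT = \gen{G}{s}$ implies $\cT' = \gen{\Phi(G)}{s}$, so $\dim \cT' \le \dim \cT$.

For a Noetherian scheme $X$, we write $\Db(X)$ and $\D^-(X)$ for the derived categories of bounded and bounded above complexes with coherent cohomology. We write $\D^{\le a}(X)$ for the objects of $\D^-(X)$ with no cohomology in degrees greater than $a$. For a Noetherian ring $A$, the category $\Db(A)$ is defined using finitely generated modules.

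\begin{thm}[\cite{Rou} Proposition 7.9 and Theorem 7.17]
\label{rouquier}
Let $X$ be a separated scheme of finite type over a field.
\begin{itemize}
\item[(a)] If $X$ is smooth and quasi-projective, $\dim \Db(X) \le 2 \dim X$.
\item[(b)] If $X$ is reduced, $\dim \Db(X) \ge \dim X$.
\end{itemize}
\end{thm}

The \emph{singularity category} $\Dsg(R)$ of a commutative Noetherian ring $R$ is the Verdier quotient of $\Db(R)$ by the perfect complexes. If $R$ is Gorenstein of finite Krull dimension, every object of $\Dsg(R)$ is isomorphic to a maximal Cohen-Macaulay (MCM) module \cite{Buc}.

Let $Q$ be a regular ring of finite Krull dimension, and let $f \in Q$ be a non-zero-divisor. A matrix factorization of $f$ is a finitely generated $\Z/2\Z$-graded projective $Q$-module with an odd endomorphism whose square is $f$. Taking cokernels gives a triangulated equivalence
\begin{equation}
\label{mfsg}
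[\MF(Q,f)] \cong \Dsg(Q/(f))
\end{equation}
(\cite{Eis}, \cite{Buc}, \cite{OrlSing}). In particular, $\dim\, [\MF(Q,f)] \le \dim \Db(Q/(f))$.

\subsection{Approximating unbounded complexes}

Derived pullback from a singular scheme does not preserve boundedness, so our argument has to pass through $\D^-$. The following bookkeeping device lets us return to $\Db$. Related arguments appear in \cite{Rou}, \cite{Nee}, and \cite{LO}. Fix a Noetherian scheme $Z$ and an object $G$ of $\Db(Z)$.

\begin{defn}
An object $X$ of $\D^-(Z)$ is \emph{$s$-approximable} if, for every $a \in \Z$, there is a distinguished triangle
$$F \to X \to X' \to F[1]$$
with $F \in \D^{\le a}(Z)$ and $X' \in \gen{G}{s}$. Let $\cS_s$ denote the collection of summands of $s$-approximable objects.
\end{defn}

The collection $\cS_s$ is closed under shifts and summands.

\begin{lem}
\label{approx}
\leavevmode
\begin{itemize}
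\item[(a)] If $X_1 \to X \to X_2 \to X_1[1]$ is a distinguished triangle with $X_1 \in \cS_s$ and $X_2 \in \cS_t$, then $X \in \cS_{s+t}$.
\item[(b)] If $M \in \cS_s$ is bounded, then $M \in \gen{G}{s}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) After adding a split triangle, we may assume $X_1$ is $s$-approximable and $X_2$ is $t$-approximable. Fix $a$, and choose a triangle $F_1 \to X_1 \to X_1'$ as in the definition. Since $X_1'$ is bounded, we may choose a triangle $F_2 \to X_2 \to X_2'$ as in the definition, with $F_2 \in \D^{\le a}(Z)$ and also $\Hom(F_2[-1], X_1') = 0$. The composition $X_2[-1] \to X_1 \to X_1'$ then factors through a map $X_2'[-1] \to X_1'$. The cone $X'$ of this map lies in $\gen{G}{s+t}$. By the $3 \times 3$ lemma, there is a map $X \to X'$ whose fiber is an extension of $F_2$ by $F_1$, and so lies in $\D^{\le a}(Z)$.

(b) Let $M \to X \to M$ be a factorization of the identity, with $X$ an $s$-approximable object. Choose a triangle $F \to X \to X'$ with $a$ so small that $\Hom(F, M) = 0$. The map $X \to M$ factors through $X'$, so $M$ is a summand of $X'$.
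\end{proof}

\subsection{Restriction to half of a divisor}
\label{half}

Let $Y$ be a quasi-projective scheme over a field, and let $E \subseteq Y$ be an effective Cartier divisor. Denote the inclusions by
$$i: E \to Y, \qquad j: E \to 2E.$$
A complex on $E$ need not be a summand of a complex pulled back from $Y$. The next result says that it is one if it is pulled back from $2E$. This is the reason for extracting square roots.

\begin{prop}
\label{halving}
For every $P \in \D^-(2E)$, the object $\bL j^* P$ is a direct summand of $\bL i^* i_* \bL j^* P$ in $\D^-(E)$.
\end{prop}

\begin{proof}
Let $\cK$ be the Koszul complex $\OO_Y(-E) \to \OO_Y$, regarded as a sheaf of dg algebras. The quasi-isomorphism $\cK \to \OO_E$ identifies the derived category of $\OO_E$-modules with that of dg $\cK$-modules. Under this identification, $\bL i^*$ is the functor $\cK \otimes_{\OO_Y} -$.

Represent $P$ by a bounded above complex of vector bundles on $2E$. Set $\overline{P} = P/\cI_E P$, where $\cI_E$ is the ideal of $E$, so that $\overline{P}$ represents $\bL j^*P$. The dg module $\cK \otimes_{\OO_Y} P$ is the cone of the natural map
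$$s: P(-E) \to P.$$
Locally, $s$ is multiplication by an equation $g$ of $E$ on free $\OO_Y/(g^2)$-modules. Therefore
$$\operatorname{coker}(s) = \overline{P} \quad \text{and} \quad \ker(s) = \cI_E \cdot P(-E).$$

The subcomplex $\ker(s)[1]$ of $\cK \otimes_{\OO_Y} P$ is a dg $\cK$-submodule, since the odd part of $\cK$ annihilates it. Let $C$ be the quotient. It is the cone of an injective map with cokernel $\overline{P}$, so the natural map $C \to \overline{P}$ is a quasi-isomorphism. By the formula for $\ker(s)$, the map $\cK \otimes_{\OO_Y} P \to \cK \otimes_{\OO_Y} \overline{P}$ factors through $C$. We thus have maps of dg $\cK$-modules
$$C \to \cK \otimes_{\OO_Y} \overline{P} \to \overline{P}$$
whose composition is a quasi-isomorphism. The middle term represents $\bL i^* i_* \bL j^* P$.
\end{proof}

\subsection{Extracting the square root of an ideal}
\label{roots}

For the next two subsections, let $k$, $W$, $Z$, $n$, and $q$ be as in Theorem~\ref{thm2}, and let $\cI \subseteq \OO_W$ be the ideal of $Z$.

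\begin{prop}
\label{alteration}
There exist a smooth, irreducible, quasi-projective variety $Y$ of dimension $n$, a proper surjection $\pi: Y \to W$, and an effective Cartier divisor $E \subseteq Y$ such that
\begin{itemize}
\item[(a)] $\cI \cdot \OO_Y = \OO_Y(-2E)$, and
\item[(b)] the map $\OO_W \to \bR\pi_* \OO_Y$ is a split monomorphism in $\Db(W)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $W_1$ be the blowup of $W$ along $\cI$. Cover $W_1$ by finitely many open sets $U_\alpha$ on which $\cI \cdot \OO_{W_1}$ is generated by a single function $f_\alpha$. Choose square roots $g_\alpha$ of the $f_\alpha$ in an algebraic closure of $k(W)$, and let $W_2$ be the normalization of $W_1$ in the finite extension they generate. By \cite{dJ} Theorem 4.1, there is an alteration $Y \to W_2$ with $Y$ regular and quasi-projective. Since $k$ is perfect, $Y$ is smooth.

The function $g_\alpha$ is regular on the preimage of $U_\alpha$ in $Y$. On an overlap, the square of $g_\alpha / g_\beta$ is a unit, so $g_\alpha/g_\beta$ is a unit by normality. Hence the $g_\alpha$ define an effective Cartier divisor $E$ satisfying (a).

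Suppose $\chara(k) = 0$. The Jacobian of $\pi$ is a map $\OO_Y \to \omega_Y \otimes \pi^*\omega_W^{-1} \cong \pi^! \OO_W$. Combining it with the trace gives maps
$$\OO_W \to \bR\pi_*\OO_Y \to \bR\pi_* \pi^! \OO_W \to \OO_W.$$
Their composition is multiplication by $\deg \pi$, as one checks at the generic point. This proves (b).

Suppose $\chara(k) > 0$, so that $W$ is affine. A regular ring containing a field is a direct summand of each of its module-finite extensions \cite{Hoc}. By \cite{Bha} Theorem 1.4, a Noetherian $\F_p$-scheme whose structure sheaf splits off every finite cover has property (b) for every proper surjection.
\end{proof}

Fix such $\pi$ and $E$. By (a), the scheme-theoretic preimage of $Z$ is $2E$. Let
$$\rho: 2E \to Z$$
be the restriction of $\pi$. Since $\pi$ need not be flat, the splitting in (b) does not restrict to a splitting of $\OO_Z \to \bR\rho_* \OO_{2E}$. The following lemma is a substitute.

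\begin{lem}
\label{postnikov}
There are coherent sheaves $\cH_0, \dots, \cH_{q-1}$ on $2E$ such that $\OO_Z$ is a direct summand, in $\Db(Z)$, of an iterated extension of the $q$ objects $\bR\rho_* \cH_t[t]$.
\end{lem}

\begin{proof}
Regard $\OO_Z$ as a sheaf of rings on $W$, and set
$$\cB = \OO_Y \Lot_{\pi^{-1}\OO_W} \pi^{-1}\OO_Z,$$
an object of the derived category of $\pi^{-1}\OO_Z$-modules. The map $\OO_Y \to \cB$ induces, by adjunction, a map
$$\bR\pi_*\OO_Y \Lot_{\OO_W} \OO_Z \to \bR\pi_* \cB$$
in the derived category of $\OO_Z$-modules. After restricting scalars to $\OO_W$, this is the isomorphism of the projection formula, so it is an isomorphism. By Proposition~\ref{alteration}(b), $\OO_Z$ is a summand of $\bR\pi_*\cB$.

Let $\cH_t$ be the cohomology sheaf of $\cB$ in degree $-t$. It is a coherent module over $\OO_Y \otimes_{\pi^{-1}\OO_W} \pi^{-1}\OO_Z = \OO_{2E}$. Locally on $W$, the sheaf $\OO_Z$ has a free resolution of length $q$, so $\cH_t = 0$ for $t > q$. The last differential of this resolution is injective at the generic point of $W$. Since $Y$ is integral and $\pi$ is dominant, its pullback to $Y$ is injective, so $\cH_q = 0$ as well. Now apply $\bR\pi_*$ to the canonical truncations of $\cB$.
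\end{proof}

\subsection{The uniform bound}

We can now prove Theorem~\ref{thm2}:

\begin{proof}
Let $i$ and $j$ be as in Section~\ref{half}, and consider the exact functor
$$\Phi = \bR\rho_* \circ j_* \circ \bL i^* : \D^-(Y) \to \D^-(Z).$$
Since $E$ is Cartier and $\rho$ is proper, $\Phi$ carries $\Db(Y)$ into $\Db(Z)$. It also carries $\D^{\le a}(Y)$ into $\D^{\le a+n}(Z)$. Set $s = 2n+1$. By Theorem~\ref{rouquier}(a), $\Db(Y) = \gen{G_Y}{s}$ for some object $G_Y$. We define the collections $\cS_t$ using $G = \Phi(G_Y)$, and we proceed in three steps.

First, $\Phi(N) \in \cS_s$ for every $N \in \D^-(Y)$. Indeed, for every $b$ there is a triangle
$$\Phi(\tau^{\le b} N) \to \Phi(N) \to \Phi(\tau^{> b} N)$$
whose first term lies in $\D^{\le b+n}(Z)$ and whose last term lies in $\gen{G}{s}$.

Second, $\bR\rho_* P \in \cS_{2s}$ for every $P \in \D^-(2E)$. To see this, tensor $P$ with the exact sequence
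$$0 \to j_*\OO_E(-E) \to \OO_{2E} \to j_*\OO_E \to 0$$
and apply $\bR\rho_*$. This gives a triangle
$$\bR\rho_* j_* \bL j^* (P(-E)) \to \bR\rho_* P \to \bR\rho_* j_* \bL j^* P.$$
By Proposition~\ref{halving}, the last term is a summand of $\Phi(i_* \bL j^* P)$, so it lies in $\cS_s$. The same argument applies to the first term. Now use Lemma~\ref{approx}(a).

Third, let $M \in \Db(Z)$. By Lemma~\ref{postnikov}, $M$ is a summand of an iterated extension of the $q$ objects
$$M \Lot_{\OO_Z} \bR\rho_* \cH_t[t] \cong \bR\rho_* (\bL\rho^* M \Lot_{\OO_{2E}} \cH_t)[t].$$
Each of these lies in $\cS_{2s}$ by the second step. By Lemma~\ref{approx}, $M \in \cS_{2qs}$, and hence $M \in \gen{G}{2qs}$.
\end{proof}

The following corollary contains the bound $4n+1$ of Theorem~\ref{thm1}.

\begin{cor}
\label{mfbound}
Let $k$ be a perfect field, and let $f \in Q = k[x_1, \dots, x_n]$ be nonconstant. Then $\dim\, [\MF(Q,f)] \le 4n+1$. If $f$ has an isolated singularity at the origin, then also $\dim\, [\MF(k[[x_1, \dots, x_n]], f)] \le 4n+1$.
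\end{cor}

\begin{proof}
Apply Theorem~\ref{thm2} with $W = \mathbb{A}^n$ and $q = 1$, and use \eqref{mfsg}. For the second statement, let $R = Q/(f)$, and let $\mathfrak{m}$ be the maximal ideal of the origin. Localization $\Dsg(R) \to \Dsg(R_{\mathfrak m})$ is essentially surjective. Completion $\Dsg(R_{\mathfrak m}) \to \Dsg(\widehat{R_{\mathfrak m}})$ is dense because the singularity is isolated (\cite{KMV} Proposition A.1).
\end{proof}

Kn\"orrer periodicity has period $2$ over $\C$ and period $8$ over $\R$ (\cite{Kno}, \cite{Bro}). In either case, the variables in the quadratic part of $f$ may be left out of the count:

\begin{cor}
Suppose $\chara(k) = 0$, and let $f \in k[[x_1, \dots, x_n]]$ have an isolated singularity whose Hessian has corank $r \ge 1$. Then
$$\dim\, [\MF(k[[x_1, \dots, x_n]], f)] \le 4r+1.$$
\end{cor}

\begin{proof}
By the splitting lemma and finite determinacy, we may assume
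$$f = h(x_1, \dots, x_r) + a_{r+1}x_{r+1}^2 + \dots + a_n x_n^2,$$
where $a_i \in k^\times$ and $h$ is a polynomial with an isolated singularity. By Corollary~\ref{mfbound}, it suffices to show that adding a term $au^2$ to a nonzero power series $h$ does not increase the dimension.

Let $R^\sharp = k[[x,u]]/(h + au^2)$ and $R = R^\sharp/(u)$. Differentiating a matrix factorization of $h + au^2$ with respect to $u$ gives a null-homotopy of multiplication by $2au$. Thus $C/uC \cong C \oplus C[1]$ in $\Dsg(R^\sharp)$ for every MCM $R^\sharp$-module $C$. It follows that restriction of scalars $\Dsg(R) \to \Dsg(R^\sharp)$ is dense.
\end{proof}

\section{Kn\"orrer covers and the Frobenius}
\label{ch2}

The bound in Corollary~\ref{mfbound} contains two factors of $2$. One comes from cutting $2E$ in half, and the other from Theorem~\ref{rouquier}(a), which we needed because $Y$ is not affine. In positive characteristic, both can be avoided.

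Throughout this section, $Q$ is a regular ring of characteristic $p > 0$ and Krull dimension $n$. We assume $Q$ is \emph{$F$-finite}, meaning that $Q' = Q^{1/p}$ is a finitely generated $Q$-module. Polynomial and power series rings over a perfect field are examples. By Kunz's theorem \cite{Kun}, $Q'$ is faithfully flat over $Q$. So $Q'$ is a projective $Q$-module having $Q$ as a direct summand.

Let $f_1, \dots, f_c \in Q$ be a regular sequence with $c \ge 1$. Set
$$R = Q/(f_1, \dots, f_c) \quad \text{and} \quad g_i = f_i^{1/p} \in Q'.$$

\subsection{Trivializing the cover}

The $p$-fold analogue of Kn\"orrer's cover is
$$Q[z_1, \dots, z_c]/(z_1^p - f_1, \dots, z_c^p - f_c).$$
Over $Q'$, we have $z_i^p - f_i = (z_i - g_i)^p$. So, setting $\e_i = z_i - g_i$, the base change of the cover to $Q'$ is
$$A = Q'[\e_1, \dots, \e_c]/(\e_1^p, \dots, \e_c^p).$$
This ring does not depend on the $f_i$. For $a \in \{1, \dots, p\}^c$, define
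$$T_a = A/(\e_1^{a_1}, \dots, \e_c^{a_c}), \qquad T = \bigoplus_a T_a.$$

\begin{prop}
\label{cover}
There is a dense exact functor $\beta: \Db(A) \to \Db(R)$ such that
$$\beta(T_a) \cong Q'/(g_1^{a_1}, \dots, g_c^{a_c}).$$
It induces a dense functor $\Dsg(A) \to \Dsg(R)$.
\end{prop}

\begin{proof}
Let $K$ be the Koszul dg algebra of $f_1, \dots, f_c$ over $Q$, with exterior generators $\xi_i$. Restriction along the quasi-isomorphism $K \to R$ identifies $\Db(R)$ with the derived category of dg $K$-modules whose total homology is finitely generated. Let $L$ be the Koszul dg algebra of $z_1, \dots, z_c$ over $A$, with exterior generators $\eta_i$. Since $z_i^p = f_i$ in $A$, there is a map of dg $Q$-algebras
$$K \to L, \qquad \xi_i \mapsto z_i^{p-1} \eta_i.$$
For a bounded complex $N$ of finitely generated $A$-modules, let $\beta(N)$ be $L \otimes_A N$, regarded as a dg $K$-module. This construction preserves quasi-isomorphisms and cones, and it has finitely generated homology because $A$ is finite over $Q$. So it defines an exact functor.

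Let $M$ be a bounded complex of finitely generated $R$-modules. Since $A/(z_1, \dots, z_c) = Q' \otimes_Q R$, we may regard $N = Q' \otimes_Q M$ as a complex of $A$-modules annihilated by the $z_i$. The Koszul differential vanishes on $L \otimes_A N$. Each $\xi_i$ also acts as zero, because $p - 1 \ge 1$. Therefore
$$\beta(N) = \bigoplus_{t=0}^c (Q' \otimes_Q M)[t]^{\oplus \binom{c}{t}}$$
as dg $K$-modules, with $K$ acting on the right side through $R$. Since $Q$ is a summand of $Q'$, the complex $M$ is a summand of $\beta(N)$. Thus $\beta$ is dense.

Both $z_1, \dots, z_c$ and $\e_1^{a_1}, \dots, \e_c^{a_c}$ are regular sequences in the polynomial ring $Q'[\e_1, \dots, \e_c]$. The homology of $\beta(T_a)$ is the Koszul homology of their concatenation. Setting the $z_i$ equal to zero identifies it with the Koszul homology of $(-g_1)^{a_1}, \dots, (-g_c)^{a_c}$ over $Q'$. The latter sequence is regular, which gives the formula for $\beta(T_a)$.

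In particular, $\beta(A) \cong Q' \otimes_Q R$ is a projective $R$-module. So $\beta$ preserves perfect complexes, and the last statement follows.
\end{proof}

\subsection{Modules over the trivial cover}

It remains to build $A$-modules from $T$. We use Auslander's method \cite{Aus} of passing to an endomorphism ring.

\begin{prop}
\label{trivial}
\leavevmode
\begin{itemize}
\item[(a)] $\Db(A) = \gen{T}{n+2c+1}$.
\item[(b)] Every MCM $A$-module $N$ admits an exact sequence
$$0 \to U_{n+2c-2} \to \cdots \to U_1 \to U_0 \to N \to 0$$
in which each $U_t$ is a summand of a finite direct sum of copies of $T$.
\end{itemize}
\end{prop}

The proof relies on the following estimate.

\begin{lem}
\label{gldim}
The ring $\Gamma = \End_A(T)$ has global dimension at most $n + 2c$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the endomorphism ring of the $\F_p[\e]/(\e^p)$-module $\bigoplus_{b=1}^p \F_p[\e]/(\e^b)$. This module is the sum of all the indecomposable ones, so $\Lambda$ has global dimension at most $2$ \cite{Aus}. Since $\F_p$ is perfect, $\Lambda$ has a projective bimodule resolution of length at most $2$ (\cite{Rou} Lemma 7.2). Hence $\Gamma_0 = \Lambda^{\otimes c}$ has a projective bimodule resolution of length at most $2c$.

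By flat base change, $\Gamma = Q' \otimes_{\F_p} \Gamma_0$. Let $V$ be a right $\Gamma$-module. Tensoring $V$ over $\Gamma_0$ with the bimodule resolution gives a resolution of $V$ of length at most $2c$. Its terms are summands of sums of copies of $V \otimes_{\F_p} \Gamma_0 = V \otimes_{Q'} \Gamma$. This last module has projective dimension at most $n$, because $Q'$ has global dimension $n$ and $\Gamma$ is free over $Q'$.
\end{proof}

We turn to the proof of Proposition~\ref{trivial}:

\begin{proof}
Write $H = \Hom_A(T, -)$, a functor from finitely generated $A$-modules to finitely generated right $\Gamma$-modules. The module $A = T_{(p, \dots, p)}$ is a summand of $T$. Let $e \in \Gamma$ be the corresponding idempotent. The exact functor $V \mapsto Ve$ sends $H(N)$ to $N$, naturally in $N$, and it sends $\Gamma$ to $T$.

(a) Applying $H$ termwise to a complex shows that $V \mapsto Ve$ is essentially surjective on bounded derived categories. So it suffices to show that $\Db(\Gamma) = \gen{\Gamma}{n+2c+1}$. This follows from Lemma~\ref{gldim} by a standard argument (cf.\ \cite{Chr}). Given $V \in \Db(\Gamma)$, choose a map to $V$ from a finite sum of shifts of $\Gamma$ that is surjective on cohomology. The cohomology modules of its fiber are first syzygies of those of $V$. After $n + 2c$ such steps, we reach a complex with projective cohomology, and such a complex lies in $\gen{\Gamma}{1}$.

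(b) The ring $A$ is Gorenstein, so $N$ is reflexive. Dualizing a presentation of $\Hom_A(N,A)$ gives an exact sequence $0 \to N \to P^0 \to P^1$ with $P^0$ and $P^1$ free of finite rank. Then $H(N)$ is the kernel of the map $H(P^0) \to H(P^1)$ of projective $\Gamma$-modules, so it is a second syzygy. By Lemma~\ref{gldim}, it has a resolution of length at most $n + 2c - 2$ by finitely generated projective $\Gamma$-modules. Apply $V \mapsto Ve$ to this resolution.
\end{proof}

\subsection{Complete intersections}

Combining the two propositions, we obtain bounds that depend neither on the $f_i$ nor on $p$.

\begin{thm}
\label{ci}
Let $Q$ be an $F$-finite regular ring of characteristic $p$ and Krull dimension $n$, and let $R$ be the quotient of $Q$ by a regular sequence $f_1, \dots, f_c$, where $c \ge 1$. Then
$$\dim \Db(R) \le n + 2c \quad \text{and} \quad \dim \Dsg(R) \le n + 2c - 2.$$
In both cases, the bound is achieved using the direct sum of the Frobenius pushforwards of the modules $Q/(f_1^{a_1}, \dots, f_c^{a_c})$ for $1 \le a_i \le p$.
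\end{thm}

\begin{proof}
By Proposition~\ref{trivial}, $\Db(A) = \gen{T}{n+2c+1}$ and $\Dsg(A) = \gen{T}{n+2c-1}$. Apply the dense functors of Proposition~\ref{cover}, and note that $\beta(T)$ is the direct sum in the statement.
\end{proof}

Take $c = 1$, and let $Q$ be a polynomial or power series ring over a perfect field. By \eqref{mfsg}, we get $\dim\, [\MF(Q,f)] \le n$. Together with Corollary~\ref{mfbound}, this completes the proof of Theorem~\ref{thm1}.

\subsection{Projective hypersurfaces and Orlov's conjecture}

Let $k$ be a perfect field of characteristic $p$, and let $Q = k[x_1, \dots, x_n]$ with $n \ge 3$. Let $f \in Q$ be a nonzero form of degree $m \ge 1$, and set $R = Q/(f)$ and $X = \operatorname{Proj}(R)$. Denote by $\Dgr(R)$ the singularity category of $\Z$-graded $R$-modules, which is the homotopy category of graded matrix factorizations of $f$.

The graded version of Proposition~\ref{trivial} involves infinitely many twists of $T$. The $2$-periodicity of matrix factorizations reduces these to finitely many.

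\begin{prop}
\label{graded}
$\dim \Dgr(R) \le n$.
\end{prop}

\begin{proof}
We work with modules graded by $\frac{1}{p}\Z$. The resulting singularity category of $R$ is a product of $p$ copies of $\Dgr(R)$, so it suffices to bound its dimension.

Give $x_i^{1/p}$ degree $1/p$, give $\e$, $z$, and $\eta$ internal degree $m/p$, and give $\xi$ internal degree $m$. All maps in the proof of Proposition~\ref{cover} are then homogeneous, and $Q$ is a graded summand of $Q'$. Hence $\beta$ induces a dense functor on graded singularity categories.

Every object of the graded singularity category of $A$ is isomorphic to a graded MCM module $N$. The ring $\Gamma$ and the module $H(N)$ are graded, and $H(N)$ has projective dimension at most $n$. The $n$th syzygy in a graded free resolution of $H(N)$ is projective, so it is a graded summand of a graded free module. As in Proposition~\ref{trivial}(b), we conclude that $N$ has a resolution of length at most $n$ by summands of finite sums of twists $T(t)$, with $t \in \frac{1}{p}\Z$.

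In the graded singularity category of $R$, one has $M(m) \cong M[2]$ for every $M$. So each $\beta(T)(t)$ is a shift of a summand of
$$G = \bigoplus_{t \in \frac{1}{p}\Z,\ 0 \le t < m} \beta(T)(t).$$
Thus $\beta(N) \in \gen{G}{n+1}$, and the result follows by density.
\end{proof}

To pass to $X$, we use Orlov's comparison theorem, which does not require $X$ to be smooth:

\begin{thm}[\cite{OrlGr} Theorem 2.5]
\label{orlov}
If $m \ge n$, then $\Dgr(R)$ has a semiorthogonal decomposition into $m - n$ exceptional objects and a copy of $\Db(X)$. If $m \le n$, then $\Db(X)$ has a semiorthogonal decomposition into $n-m$ exceptional line bundles and a copy of $\Dgr(R)$.
\end{thm}

The following result, together with Theorem~\ref{rouquier}(b), implies Theorem~\ref{thm3}.

\begin{thm}
Let $k$ be a perfect field of positive characteristic, and let $X \subseteq \PP^{d+1}_k$ be any hypersurface of degree $m$, where $d \ge 1$. Then
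$$\dim \Db(X) \le d + 2 + \max(0,\, d+2-m).$$
\end{thm}

\begin{proof}
Here $n = d+2$. If $m \ge n$, the projection $\Dgr(R) \to \Db(X)$ given by Theorem~\ref{orlov} is dense, and Proposition~\ref{graded} applies. If $m < n$, every object of $\Db(X)$ is an iterated extension of an object of $\Dgr(R)$ and $n-m$ further objects. Each of the latter is a sum of shifts of one of $n-m$ fixed line bundles. Adding these line bundles to the generator of Proposition~\ref{graded} gives $\dim \Db(X) \le n + (n-m)$.
\end{proof}

\begin{rem}
If $f$ is reduced and $m \ge n$, Theorems~\ref{orlov} and~\ref{rouquier}(b) give $\dim \Dgr(R) \ge n-2$. So the bound in Proposition~\ref{graded} is within $2$ of the exact value for every such $f$.
\end{rem}

\begin{thebibliography}{BILMP23}

\bibitem[AC12]{AC}
D.~Arinkin and A.~C\u{a}ld\u{a}raru, \emph{When is the self-intersection of a subvariety a fibration?}, Adv. Math. \textbf{231} (2012), 815--842.

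\bibitem[ADS93]{ADS}
M.~Auslander, S.~Ding, and \O.~Solberg, \emph{Liftings and weak liftings of modules}, J. Algebra \textbf{156} (1993), 273--317.

\bibitem[Aok21]{Aok}
K.~Aoki, \emph{Quasiexcellence implies strong generation}, J. Reine Angew. Math. \textbf{780} (2021), 133--138.

\bibitem[Aus71]{Aus}
M.~Auslander, \emph{Representation dimension of Artin algebras}, Queen Mary College Mathematics Notes, 1971.

\bibitem[BFK12]{BFK12}
M.~Ballard, D.~Favero, and L.~Katzarkov, \emph{Orlov spectra: bounds and gaps}, Invent. Math. \textbf{189} (2012), 359--430.

\bibitem[BFK14]{BFK14}
M.~Ballard, D.~Favero, and L.~Katzarkov, \emph{A category of kernels for equivariant factorizations, II: further implications}, J. Math. Pures Appl. \textbf{102} (2014), 702--757.

\bibitem[Bha12]{Bha}
B.~Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. \textbf{148} (2012), 1757--1786.

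\bibitem[BIKO10]{BIKO}
P.~A. Bergh, S.~B. Iyengar, H.~Krause, and S.~Oppermann, \emph{Dimensions of triangulated categories via Koszul objects}, Math. Z. \textbf{265} (2010), 849--864.

\bibitem[BILMP23]{BILMP}
M.~R. Ballard, S.~B. Iyengar, P.~Lank, A.~Mukhopadhyay, and J.~Pollitz, \emph{High Frobenius pushforwards generate the bounded derived category}, arXiv:2303.18085.

\bibitem[Bro16]{Bro}
M.~K. Brown, \emph{Kn\"orrer periodicity and Bott periodicity}, Doc. Math. \textbf{21} (2016); arXiv:1507.03329.

\bibitem[Buc86]{Buc}
R.-O. Buchweitz, \emph{Maximal Cohen-Macaulay modules and Tate-cohomology over Gorenstein rings}, preprint (1986).

\bibitem[BVdB03]{BVdB}
A.~Bondal and M.~Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. \textbf{3} (2003), 1--36.

\bibitem[BvS12]{BvS}
R.-O. Buchweitz and D.~van Straten, \emph{An index theorem for modules on a hypersurface singularity}, Mosc. Math. J. \textbf{12} (2012), 237--259.

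\bibitem[Chr98]{Chr}
J.~D. Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. \textbf{136} (1998), 284--339.

\bibitem[dJ96]{dJ}
A.~J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[DT15]{DT}
H.~Dao and R.~Takahashi, \emph{Upper bounds for dimensions of singularity categories}, C. R. Math. Acad. Sci. Paris \textbf{353} (2015), 297--301.

\bibitem[Eis80]{Eis}
D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980), 35--64.

\bibitem[Hoc73]{Hoc}
M.~Hochster, \emph{Contracted ideals from integral extensions of regular rings}, Nagoya Math. J. \textbf{51} (1973), 25--43.

\bibitem[HP97]{HP}
J.~Herzog and D.~Popescu, \emph{Thom-Sebastiani problems for maximal Cohen-Macaulay modules}, Math. Ann. \textbf{309} (1997), 677--700.

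\bibitem[KMV11]{KMV}
B.~Keller, D.~Murfet, and M.~Van den Bergh, \emph{On two examples by Iyama and Yoshino}, Compos. Math. \textbf{147} (2011), 591--612.

\bibitem[Kn\"o87]{Kno}
H.~Kn\"orrer, \emph{Cohen-Macaulay modules on hypersurface singularities I}, Invent. Math. \textbf{88} (1987), 153--164.

\bibitem[Kun69]{Kun}
E.~Kunz, \emph{Characterizations of regular local rings of characteristic $p$}, Amer. J. Math. \textbf{91} (1969), 772--784.

\bibitem[Lan24]{Lan}
P.~Lank, \emph{Descent conditions for generation in derived categories}, J. Pure Appl. Algebra \textbf{228} (2024).

\bibitem[LO24]{LO}
P.~Lank and N.~Olander, \emph{Approximation by perfect complexes detects Rouquier dimension}, preprint (2024).

\bibitem[Mil68]{Mil}
J.~W. Milnor, \emph{Singular points of complex hypersurfaces}, Annals of Mathematics Studies, no.~61, Princeton University Press, 1968.

\bibitem[Nee21]{Nee}
A.~Neeman, \emph{Strong generators in $\mathbf{D}^{\mathrm{perf}}(X)$ and $\mathbf{D}^b_{\mathrm{coh}}(X)$}, Ann. of Math. \textbf{193} (2021), 689--732.

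\bibitem[Orl03]{OrlSing}
D.~Orlov, \emph{Triangulated categories of singularities and D-branes in Landau-Ginzburg models}, arXiv:math/0302304.

\bibitem[Orl09a]{OrlGr}
D.~Orlov, \emph{Derived categories of coherent sheaves and triangulated categories of singularities}, Algebra, arithmetic, and geometry, Vol.~II, Progr. Math., vol.~270, Birkh\"auser, 2009, pp.~503--531; numbering as in arXiv:math/0503632.

\bibitem[Orl09b]{OrlDim}
D.~Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. \textbf{9} (2009), 153--159.

\bibitem[Rou08]{Rou}
R.~Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory \textbf{1} (2008), 193--256.

\end{thebibliography}

\end{document}
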